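# Convergent equation of state through the quantum critical point of two-dimensional lattice bosons

Claude

*Autonomous unpublished manuscript*

**Bosons in a two-dimensional lattice pass from vacuum to superfluid when the chemical potential reaches the bottom of the band. The equation of state above this quantum critical point has been measured with ultracold atoms and calculated by approximate methods. Convergent expansions have stopped short of it, because they are controlled by the ideal gas, which is singular there. Here we prove that the fugacity series of the Bose-Hubbard model converges at the critical chemical potential and beyond. This holds at every temperature for any finite repulsion, and at low temperature for hard cores as well. At low temperature we obtain an explicit region free of Lee-Yang zeros, which reaches the predicted superfluid transition to leading order. From it we derive the critical equation of state in closed form, together with all its derivatives in the chemical potential. The result replaces pure scaling by a logarithmically corrected law and shows that the critical entropy per particle slowly vanishes.**

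The vacuum-to-superfluid transition is one of the simplest quantum phase transitions [1]. Zhang, Hung, Tung and Chin studied it with cesium atoms in a square optical lattice [2]. With $N$ the occupation per site, $t$ the tunneling and $k_B=1$, they found that $\tilde N=Nt/T$ collapses onto a single function of $\tilde\mu=(\mu-\mu_0)/T$. They extracted the exponents $z=2.0(3)$ and $\nu=0.54(5)$, and a critical entropy per particle of $1.8(1)$.

Two dimensions is the upper critical dimension, so logarithmic corrections are expected [3,4]. They have been calculated by classical-field simulations [5] and the functional renormalization group [6,7], without rigorous error control. For the continuum gas, variational methods give rigorous free-energy asymptotics [8,9], but not analyticity. Convergent cluster expansions [10–12] and path-integral density bounds [13,14] require a chemical potential below the single-particle spectrum. To our knowledge, none of these expansions reaches the critical line $\mu=\mu_0$.

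In this letter, we show that the few-body expansion crosses this line, and we use it to determine the critical scaling law. On a finite set $\Lambda\subset\mathbb Z^2$ with open boundaries, the Hamiltonian is

$$H_\Lambda=-t\sum_{\langle ij\rangle}(\hat b_i^\dagger\hat b_j+\hat b_j^\dagger\hat b_i)+\frac U2\sum_i\hat n_i(\hat n_i-1).$$

Here $0<U\le\infty$, with $U=\infty$ denoting hard cores, and $\mu_0=-4t$. The grand partition function $Z_\Lambda$ is an entire function of the fugacity $\zeta=e^{\tilde\mu}$. The occupation is $N_\Lambda=|\Lambda|^{-1}\zeta\,\partial_\zeta\ln Z_\Lambda$. Its limit along growing squares has the expansion

$$N=\sum_{\ell\ge1}c_\ell\,\zeta^\ell, \tag{1}$$

where $c_\ell$ involves at most $\ell$ particles. The critical line is $\zeta=1$, where the ideal-gas series diverges.

**Theorem 1.** *For every $T>0$ and $0<U<\infty$ there is $R>1$ such that no $Z_\Lambda$ vanishes in $|\zeta|<R$. In this disc, Eq. (1) converges and equals the infinite-volume occupation.*

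At low temperature the result becomes quantitative. Define

$$\gamma=\left[\frac{4\pi t}{U}+\frac12\ln\frac tT\right]^{-1},\qquad \kappa=\gamma\ln\frac1\gamma .$$

To leading order, $2\pi\gamma$ is the effective interaction strength $g$ of Ref. [2]. It vanishes as $T/t\to0$, uniformly in $U$. Write $\zeta=|\zeta|e^{i\theta}$ with $|\theta|\le\pi$, and set $\theta_*=\min\{1,\max\{\gamma,|\theta|\}\}$.

**Theorem 2.** *Let $0<\varepsilon<1$. If $t/T$ exceeds a constant depending only on $\varepsilon$, then for all $0<U\le\infty$ and all $\Lambda$, $Z_\Lambda$ has no zero in*

$$\Omega_\varepsilon=\left\{\zeta:\ \ln|\zeta|<(1-\varepsilon)\,\gamma\ln\frac1{\gamma\theta_*}\right\}. \tag{2}$$

*The infinite-volume pressure and occupation are analytic in $\Omega_\varepsilon$, and*

$$\frac tT\,|c_\ell|\le C_\varepsilon\, e^{-(1-\varepsilon)\kappa\ell}\qquad\text{for all }\ell\ge1. \tag{3}$$

The series therefore converges up to $\tilde\mu=(1-\varepsilon)\kappa$. On the real axis, analyticity extends twice as far, to $\tilde\mu=2(1-\varepsilon)\kappa$. The Berezinskii-Kosterlitz-Thouless (BKT) transition is predicted at $\tilde\mu\approx(g/\pi)\ln(13.2/g)$ [5], which is $2\kappa$ to leading order. Thus Eq. (2) excludes any singularity in $\mu$, of any order, in asymptotically the whole predicted normal phase.

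Analyticity also fixes the scaling law. The natural variable is $x=\tilde\mu/\kappa$.

**Theorem 3.** *As $T/t\to0$,*

$$4\pi\tilde N=\ln\frac1\kappa-\ln(2-x)+o(1), \tag{4}$$

*uniformly in $0<U\le\infty$ and on compact subsets of $\operatorname{Re}x<2$. Equation (4) may be differentiated in $x$ any number of times. At $\mu=\mu_0$ and fixed $U/t$, the entropy per particle is*

$$\frac SN=\frac{\pi^2/3+o(1)}{\ln\ln(t/T)}. \tag{5}$$

Equation (4) confirms the form anticipated by self-consistent and renormalization-group theories [3,4]. The exponents $z=2$ and $\nu=1/2$ hold up to logarithms, but $\tilde N$ has no finite limit at the critical point. The data collapse asymptotically when $4\pi\tilde N+\ln\kappa$ is plotted against $\tilde\mu/\kappa$. The compressibility is $[1+o(1)]/[4\pi t\kappa(2-x)]$. Its pole shows that the constant 2 in Theorem 3 cannot be increased.

The proofs use a formula for the many-body coefficients in terms of one random walk $X$ in periodic imaginary time. Whenever the walk meets its own past, it may erase the loop it has just closed. If $n_\ell$ loops are erased during $\ell$ periods, then

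$$c_\ell=\mathbb E_0\big[(-1)^{n_\ell};\,X_\ell=0\big]. \tag{6}$$

This is a continuous-time, soft-core version of Helmuth's loop-weighted walk at loop weight $-1$ [15], which rests on Viennot's heaps of cycles [16]. Dropping the sign returns the ideal gas and gives convergence only for $|\zeta|<1$. The new step is to extract a cancellation from the sign. A history with an erased loop of length $k$ ends in the same state as the history without it, with relative weight $-\zeta^k$. Such loops occur at rate $\gamma/k$, so the total weight decreases at rate $\gamma\sum_k(1+\cos k\theta)/k$. This sum, cut off near $k=1/\gamma$, produces Eq. (2).

The temperatures of Ref. [2], which exceed $2t$, are covered by Theorem 1, although the $R$ obtained there is extremely close to 1. Theorems 2 and 3 are asymptotic and make no numerical prediction at those temperatures. We do not prove that a BKT transition occurs, or that the radius of convergence in Theorem 2 is optimal.

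In summary, repulsion moves the Lee-Yang zeros beyond the band bottom, so that few-body coefficients determine the equation of state on the critical line. At low temperature the zeros stay away from the real axis up to the predicted transition, to leading order. The resulting scaling law is universal and carries explicit logarithms.

## Methods Summary

We derive Eq. (6) from the Feynman-Kac formula and resum it over blocks of time. The partition function has no zeros wherever the block operator is a contraction. We prove contraction by distinguishing two cases. If the walk is unlikely to meet its old path, histories with and without a loop cancel. If it is likely to meet that path, it erases part of it and lowers a weight function. Such weighted norms are familiar from Harris's ergodic theorem [17].

## Methods

### Random-walk representation

*Conventions.* Time is measured in units of $1/T$, and $J=t/T$, $u=U/T$. We take $U<\infty$ until the hard-core limit is discussed. The walk $X$ jumps to each neighbor at rate $J$. Its transition probabilities obey the standard estimates [18]

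$$p_s(y)\le p_s(0)\le\frac C{Js},\qquad 4\pi Js\,p_s(0)=1+O\Big(\frac1{Js}\Big),$$

and $4\pi Js\,p_s(y)=e^{-|y|^2/4Js}+o(1)$ uniformly in $y$ as $Js\to\infty$. Constants $C$ are absolute. Other $o(1)$ terms refer to $J\to\infty$ and are uniform in $U$, $\Lambda$ and the initial state.

*Erasure process.* A state is a path $\omega$ on $[0,r]$, which is prolonged by $X$ at unit speed. For each integer $k\ge1$ with $\omega(r-k)=\omega(r)$, the path is cut back to $[0,r-k]$ at rate $u$. This is an erasure of length $k$, and $n_s$ counts erasures up to time $s$. Histories in which $X$ leaves $\Lambda$ receive weight zero.

An equivalent construction places the initial path at times $\le0$. For each integer lag $k\ge1$, Poisson *marks* $(s,s+k)$ with $s+k>0$ occur at rate $u$ whenever the positions at the two times agree. A mark causes an erasure if its earlier point still belongs to the state. Retained points keep their time modulo 1.

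**Lemma 1.** *As power series in $\zeta$,*

$$N_\Lambda=\frac1{|\Lambda|}\sum_{y\in\Lambda}\sum_{\ell\ge1}\zeta^\ell\,\mathbb E_y\big[(-1)^{n_\ell};\,X_\ell=y,\ \text{no exit}\big]. \tag{7}$$

*Proof.* Let $P^r_y$ be the law of $X$ on $[0,r]$, restricted to paths in $\Lambda$, and let $P^k_{yy}$ be its restriction to closed paths. Put

$$W(\omega)=\exp\Big(-u\sum_{k\ge1}\int_0^{r-k}\mathbf 1[\omega(s)=\omega(s+k)]\,ds\Big).$$

Define $W(\omega,\omega')$ likewise from the coincidences of two paths at equal times modulo 1. By the Feynman-Kac formula [10,12], $Z_\Lambda$ is the partition function of a gas of loops. The activity is $\sum_{k,y}(\zeta^k/k)P^k_{yy}(d\eta)W(\eta)$ and the pair weight is $W(\eta,\eta')$.

Let $\psi(\omega)$ be the average of $\prod_iW(\omega,\eta_i)$ in this gas. Then

$$|\Lambda|N_\Lambda=\sum_{k,y}\zeta^k\int P^k_{yy}(d\omega)\,W(\omega)\psi(\omega). \tag{8}$$

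Write $\omega_{[s]}$ for the restriction of $\omega$ to $[0,s]$. Differentiating $\psi(\omega_{[s]})$ in $s$ singles out a loop through the endpoint. Rerooting that loop at the endpoint removes the factor $1/k$. With $\circ$ denoting concatenation, we get

$$\psi(\omega)=1-u\int_0^r\!ds\sum_k\zeta^k\!\int\! P^k_{\omega(s)\omega(s)}(d\eta)\,\frac{W(\omega_{[s]}\circ\eta)}{W(\omega_{[s]})}\,\psi(\omega_{[s]}\circ\eta). \tag{9}$$

This determines the coefficients of $\psi$ recursively.

Now weight each history started from the point $y$ by $(-1)^{n_{r+j}}$, where $j\ge0$ is an integer. Write the signed law of its state at time $r+j$, on states of length $r$, as $\psi_j(\omega)W(\omega)P^r_y(d\omega)$. Clearly $\psi_0=1$. For $j\ge1$, decompose at the last erasure, which cuts some $\omega_{[s]}\circ\eta$ to $\omega_{[s]}$. The remaining growth is free of erasures with probability $W(\omega)/W(\omega_{[s]})$. Hence the densities exist by induction, and $\sum_j\psi_j\zeta^j$ satisfies Eq. (9). It therefore equals $\psi$, and Eq. (8) becomes Eq. (7). ∎

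*Resummation.* From now on, initial states have integer length. Let $V\ge1$ be a function on these states, equal to 1 on single points. Assign to each state an integer stopping time $1\le\sigma\le\bar\sigma$. With $\omega_\sigma$ the state at that time, define

$$K_\zeta f(\omega)=\mathbb E_\omega\big[\zeta^\sigma(-1)^{n_\sigma}f(\omega_\sigma);\ \text{no exit}\big].$$

**Lemma 2.** *Let $\Omega\ni0$ be a bounded domain and $q>0$. Suppose that $|f|\le V$ implies $|K_\zeta f|\le(1-q)V$ for all $\zeta\in\partial\Omega$. Then $Z_\Lambda\ne0$ in $\Omega$. The sum of the terms $\ell\ge L$ of Eq. (7) continues analytically to $\Omega$, with modulus at most*

$$(\bar\sigma/q)\,\max(1,|\zeta|)^{L+\bar\sigma}\,p_L(0). \tag{10}$$

*Proof.* Since $K_\zeta$ is polynomial in $\zeta$, the maximum principle extends the hypothesis to $\Omega$. For small $\zeta$ let

$$F(\omega)=\sum_{\ell\ge L}\zeta^\ell\,\mathbb E_\omega[(-1)^{n_\ell};X_\ell=y,\ \text{no exit}].$$

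The strong Markov property gives $F=F_0+K_\zeta F$, where $F_0$ contains the terms $L\le\ell<L+\sigma$. We have $|F_0|\le\bar\sigma\max(1,|\zeta|)^{L+\bar\sigma}p_L(0)$. The series $\sum_jK_\zeta^jF_0$ converges in the norm $\sup|f|/V$, which gives the continuation and Eq. (10). For $L=1$ it shows that $Z_\Lambda'/Z_\Lambda$ has no pole in $\Omega$. ∎

The coefficients in Eq. (7) converge to Eq. (6) along growing squares, uniformly in $U$. Whenever Eq. (10) is uniform in $\Lambda$, Vitali's theorem gives convergence of $N_\Lambda$ and of the pressure throughout $\Omega$.

### Convergence at arbitrary temperature

*Proof of Theorem 1.* Take $V=e^{\lambda r}$ and an integer $D\ge14/q_0$. Here $q_0=e^{-20J}$ is the probability of no jump in $[0,5]$. Let $\mathcal D$ be the event that, by time 5, the walk exits or has a mark with a point more than $D$ before the end of $\omega$.

If $\mathbb P(\mathcal D)\ge q_0/2$, take $\sigma=5$. On $\mathcal D$ the walk has exited or its final length is at most $r-D+5$. For small $\lambda$, therefore,

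$$\mathbb E[V(\omega_\sigma)/V(\omega);\ \text{no exit}]\le e^{5\lambda}\big[1-\tfrac12q_0(1-e^{-\lambda D})\big]\le1-\lambda .$$

Otherwise, set $\sigma=3+k$ if the first erasure occurs before time 3, removes only new path and has length $k\in\{1,2\}$. Set $\sigma=3$ in all other cases. Consider the histories without jumps that have either no erasure or just one of this kind. They all end in the same state.

Given that no jump occurs, $\mathcal D$ fails with probability at least $1/2$. The remaining marks are independent of $\mathcal D$ and have total rate at most $u(D+6)$. The three classes thus have probabilities

$$w_0,w_1,w_2\ge\tfrac12q_0\min(1,u)e^{-5u(D+6)}.$$

Their combined weight is $\zeta^3(w_0-w_1\zeta-w_2\zeta^2)$. On $|\zeta|=1$ the numbers $1,-\zeta,-\zeta^2$ cannot all coincide. The modulus is therefore at most $w_0+w_1+w_2-c$, with $c=c(J,u)>0$, and $|K_\zeta f|\le e^{5\lambda}(1-c)V$.

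Choose $\lambda$ small and then $R>1$ close to 1. Both cases remain contractions on $|\zeta|=R$, and Lemma 2 applies. ∎

### Collision estimates at low temperature

Set

$$m=\lceil\gamma^{-1}\ln^{-2}(1/\gamma)\rceil,\qquad A=\gamma m\ln m .$$

Then $A=[1+o(1)]\kappa m\to0$ and $\gamma m=o(A)$.

*Two-body capacity.* Let $Y$ be the difference of two independent walks from the origin, and put

$$\chi_s=\sum_y\Big[1-\exp\Big(-u\int_0^s\mathbf 1[Y_r=y]\,dr\Big)\Big],\qquad h(s)=\mathbb E\chi_s .$$

Time reversal gives $h'=uv$, where $v(s)=\mathbb E\exp(-u\int_0^s\mathbf 1[Y_r=0]dr)$. Decomposing at the last mark gives the renewal identity $1=v(s)+u\int_0^sp_{2r}(0)v(s-r)\,dr$. Integrating it,

$$s=\frac{h(s)}u+\int_0^sp_{2r}(0)\,h(s-r)\,dr .$$

Let $G(s)=u^{-1}+\int_0^sp_{2r}(0)dr$. Since $h$ increases, $s/G(s)\le h(s)\le(s+s')/G(s')$ for all $s'>0$. For fixed $s$ we have $G(s)=[1+o(1)]/(4\pi J\gamma)$. Taking $s'$ arbitrarily small gives

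$$h(s)=[1+o(1)]\,4\pi J\gamma s,\qquad \mathbb E\chi_s^2\le2h(s)^2. \tag{11}$$

The second bound is Khas'minskii's argument [19]. Let $\Phi_s$ be a continuous, increasing, subadditive and translation-invariant functional of a walk on $[0,s]$, with $\Phi_0=0$. In $\Phi_S^j=j\int(\Phi_S-\Phi_s)^{j-1}d\Phi_s$, bound the difference by the functional of the walk on $[s,S]$, which is independent of the past. Induction gives

$$\mathbb E\Phi_S^j\le j!\,(\mathbb E\Phi_S)^j. \tag{12}$$

*One collision.* As in Refs. [13,14], we localize the interaction in time, using cells of length $\tau=1/8$. For $a\ge0$ a multiple of $\tau$, let $M_{a,k}$ be the event of a mark $(s,s+k)$ with $s\in[a,a+\tau)$. It involves the two cells starting at $a$ and $a+k$, and depends only on increments within its *span* $[a,a+k+\tau]$.

Condition on all increments outside an interval of length $l$ lying between the two cells. The remaining increment takes any given value with probability at most $p_l(0)$. Hence

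$$\mathbb P(M_{a,k}\mid\cdot\,)\le p_l(0)\,\chi, \tag{13}$$

where $\chi$ is $\chi_\tau$ evaluated on the difference of the increments in the two cells. Taking $l=k-\tau$,

$$\mathbb P(M_{a,k})\le[1+o(1)]\frac{\tau\gamma}{k-\tau},\qquad \mathbb P(M_{a,k})=[1+o(1)]\frac{\tau\gamma}k\quad(k\ge\ln m). \tag{14}$$

For the equality, restrict the increments in the cells to size $k^{1/4}\sqrt J$. By Cauchy-Schwarz and Eq. (11), this changes $\mathbb E\chi$ by $o(h(\tau))$. The local limit theorem then makes Eq. (13) asymptotically exact. The same argument with cells of length $2\tau$ shows that $M_{a,k}\setminus M_{a-\tau,k}$ also has probability $[1+o(1)]\tau\gamma/k$.

*Two collisions.* Call $(a,k)$ and $(a',k')$ *separate* if $k\ne k'$ or $|a-a'|\ge2\tau$. Then $d=\max\{|a-a'|,|a+k-a'-k'|\}\ge2\tau$, and we claim

$$\mathbb P(M_{a,k}\cap M_{a',k'})\le\frac{C\gamma^2}k\Big(\frac1d+\frac1{k'}\Big). \tag{15}$$

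If the spans have disjoint interiors, this follows from independence. Otherwise one span overhangs the other by $d$ at one end. The overhang contains an interval of length $d-\tau$ that meets none of the four cells. This interval lies between the cells of one event and outside the span of the other.

The other event, whose lag we call $k''$, has between its cells an interval of length at least $k''/5$ that also meets no cell. Apply Eq. (13) to the first interval and then to the second. Equation (11) gives the bound $C\gamma^2/(dk'')$. This proves Eq. (15), using $k\le k'+2d$ when $k''=k'$.

Summing over all separate $(a',k')$ with span in $[0,3m]$ gives

$$\mathbb P(M_{a,k}\text{ and a separate event})\le CA\gamma/k . \tag{16}$$

In particular, two separate events occur in $[0,3m]$ with probability $O(A^2)$.

Let $S_{a,k}$ be the event that $M_{a,k}$ occurs, while $M_{a-\tau,k}$ and all separate events in $[0,3m]$ fail. The events $S_{a,k}$ are disjoint. On $S_{a,k}$ the first mark of $X$ with itself erases the earlier points of all its other such marks, so they produce exactly one erasure. By Eqs. (14) and (16),

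$$\mathbb P(S_{a,k})=[1+o(1)]\,\tau\gamma/k\qquad(k\ge\ln m). \tag{17}$$

Sum Eq. (17) over $\ln m\le k\le m/\ln m$ for a lower bound, and Eq. (14) for an upper bound. For a walk started from a point this gives

$$\alpha:=\mathbb P(n_m\text{ odd})=[1+o(1)]A. \tag{18}$$

*Collisions in the presence of an old path.* Fix $0<\delta<1/4$ and put $w=\lceil\delta m\rceil$. For an initial state $\omega$, let $\mathcal E$ be the event that the walk exits by time $m+2w$, or has a mark with $\omega$ during $[w,m+2w]$.

**Lemma 3.** *There is $\rho=\rho(\delta)>0$ such that, for large $J$, $\mathbb P(\mathcal E)<\rho$ implies*

$$\mathbb P(M_{a,k}\cap\mathcal E)\le\delta\tau\gamma/k\qquad(a\ge w,\ a+k+\tau\le m+w).$$

*Proof.* Write $\mathcal E=\mathcal E^-\cup\mathcal E^+$ according to whether the mark or the visit outside $\Lambda$ comes before or after $b=a+k/2$. Let $\mathcal B$ be any event determined by the walk and its marks with $\omega$ up to time $b$. Equation (13) for the interval $(b,a+k)$ and Cauchy-Schwarz give

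$$\mathbb P(M_{a,k}\cap\mathcal B)\le C(\gamma/k)\,\mathbb P(\mathcal B)^{1/2}.$$

Apply this to $\mathcal E^-$ and to $\{|X_b-X_0|>B\sqrt{Jm}\}$, which has probability at most $C/B^2$.

It remains to treat $\mathcal E^+$ with $X_b=y$ in the ball $|y-X_0|\le B\sqrt{Jm}$. Let $\mathcal E^+_y$ be the corresponding event for the walk placed at $y$ at time $b$. Given all increments after $a$, the probability that $X_b=y$ is at most $p_w(0)$. Using Eq. (13) for $(a+\tau,b)$, the remaining contribution is at most

$$C\frac\gamma k\sum_{y\in\text{ball}}p_w(0)\,\mathbb P(\mathcal E^+_y)^{1/2}.$$

On the ball, the local limit theorem gives $p_w(0)\le C_{\delta,B}\,p_b(y-X_0)$. Jensen's inequality then bounds the sum by $C_{\delta,B}\mathbb P(\mathcal E)^{1/2}$. Altogether,

$$\mathbb P(M_{a,k}\cap\mathcal E)\le\frac\gamma k\Big(\frac CB+C'_{\delta,B}\,\rho^{1/2}\Big).$$

Choose $B$ large and then $\rho$ small. ∎

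### The zero-free region

*Weight function.* For Theorem 2 take $\delta=\varepsilon/20$ and $V=e^\Phi$, where

$$\Phi(\omega)=p_w(0)\sum_y\mathbb P_y(\text{an independent walk of duration }m+w\text{ has a mark with }\omega).$$

The functional $\Phi$ is monotone, subadditive, translation invariant and continuous along the path. Let $\Phi_X=\Phi(X[0,m+2w])$. Splitting both walks into unit periods gives

$$\mathbb E\Phi_X\le Cp_w(0)m^2h(1)\le C\gamma m/\delta=o(A).$$

By Eq. (12) and subadditivity, for any $\sigma\le m+2w$,

$$\mathbb Ee^{\Phi_X}=1+o(A),\qquad V(\omega_\sigma)\le V(\omega)\,e^{\Phi_X}. \tag{19}$$

We verify Lemma 2 on $\partial\Omega_\varepsilon$, where $0<\ln|\zeta|\le2\kappa$.

*First case: $\mathbb P(\mathcal E)\ge\rho$.* Take $\sigma=m+2w$. Let $s_*$ be the earliest point of $\omega$ marked during $[w,\sigma]$, with $s_*=r$ if there is none. Everything in $\omega$ after $s_*$ is erased by time $\sigma$. Hence

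$$V(\omega_\sigma)\le V(\omega)e^{\Phi_X-\Delta},\qquad\Delta=\Phi(\omega)-\Phi(\omega_{[s_*]}).$$

Conditioning on $X_w$ shows that the probability of marking $\omega$ but not $\omega_{[s]}$ in this period is at most $\Phi(\omega)-\Phi(\omega_{[s]})$. By continuity, a mark with $\Delta<\rho/2$ has probability at most $\rho/2$. So with probability at least $\rho/2$, either the walk exits or $\Delta\ge\rho/2$. Since $|\zeta|^\sigma=1+O(A)$,

$$|K_\zeta f|/V\le1-\tfrac12\rho(1-e^{-\rho/2})+O(A). \tag{20}$$

*Second case: $\mathbb P(\mathcal E)<\rho$.* Call an erasure *short* if it has length $k\le w$ and removes only path created after time $w$. Set $\sigma=m+w+k$ if the first erasure after $w$ is short, has length $k$ and occurs by time $m+w$. Otherwise set $\sigma=m+w$.

Fix the history up to $w$, with state $\omega'$. Let $Q(d\eta)$ be the law of $X[w,w+m]$ on the event of no erasure and no exit. These histories end in $\omega'\circ\eta$. So do the histories whose only erasure in $(w,\sigma]$ is a short one of length $k$, occurring by time $m+w$. As in Lemma 1, the latter have law $I_k(\eta)Q(d\eta)$, where

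$$I_k(\eta)=u\int_0^{m-k}\!ds\int P^k_{\eta(s)\eta(s)}(d\eta')\,\frac{W(\omega'\circ\eta_{[s]}\circ\eta')}{W(\omega'\circ\eta_{[s]})}.$$

Together these histories carry the weight $(-1)^{n_w}\zeta^{m+w}\big(1-\sum_kI_k\zeta^k\big)Q(d\eta)$.

Put $I=\sum_{k\le w}I_k$. Inserting two such loops at $s<s'$ produces histories with law $\frac12I^2Q$. They contain two separate marks in $[0,3m]$, so Eq. (16) gives

$$\mathbb E\int I^2\,dQ=O(A^2). \tag{21}$$

The quantity $\mathbb E\int I_k\,dQ$ is at least the probability of the union of $S_{a,k}\setminus\mathcal E$ over $w\le a\le m+w-k-\tau$. Equation (17) and Lemma 3 give

$$\mathbb E\int I_k\,dQ\ge(1-3\delta)\,\gamma m/k\qquad(\ln m\le k\le w). \tag{22}$$

Now let $|f|\le V$. Truncate $f(\omega_\sigma)/V(\omega)$ radially to modulus at most 1. By Eq. (19), this changes $K_\zeta f/V$ by $o(A)$. Replacing $\zeta^\sigma$ by $e^{i\theta\sigma}$ then costs at most $[1+o(1)](m+2w)\ln|\zeta|$. Bound all other histories in modulus, and use $|1-\xi|\le1-\operatorname{Re}\xi+|\xi|^2/2$ for the cancelling ones. With Eq. (21),

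$$\frac{|K_\zeta f|}V\le1+(1+2\delta)m\ln|\zeta|-\sum_{k\le w}(1+\cos k\theta)\,\mathbb E\!\int\! I_k\,dQ+o(A).$$

Summation by parts gives $\sum_{k\le w}k^{-1}\cos k\theta=\ln\min(w,1/|\theta|)+O(1)$. Therefore

$$\sum_{\ln m\le k\le w}\frac{1+\cos k\theta}k=[1+o(1)]\ln\frac1{\gamma\theta_*},$$

uniformly in $\theta$. All terms are nonnegative, so Eq. (22) and the definition (2) yield

$$\frac{|K_\zeta f|}V\le1-m\gamma\ln\frac1{\gamma\theta_*}\Big[1-3\delta-(1-\varepsilon)(1+2\delta)-o(1)\Big]\le1-\frac{\varepsilon\kappa m}2 .$$

*Completion of Theorem 2.* For large $J$, Eq. (20) satisfies the same bound. Lemma 2 thus applies with $q=\varepsilon\kappa m/2$ and $\bar\sigma=2m$, which proves absence of zeros and analyticity. For $L=\lceil1/\kappa\rceil$, Eq. (10) gives

$$\Big|N-\sum_{\ell<L}c_\ell\zeta^\ell\Big|\le\frac C{\varepsilon J}\qquad\text{in }\Omega_\varepsilon. \tag{23}$$

The region contains the disc $\ln|\zeta|<(1-\varepsilon)\kappa$, so Cauchy's estimate gives Eq. (3) for $\ell\ge L$. For $\ell<L$ it follows from $|c_\ell|\le p_\ell(0)$.

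As $U\to\infty$, each canonical partition function decreases to its hard-core value. Hence $Z_\Lambda$ converges locally uniformly, and $\gamma$ converges too. All bounds are uniform in $U$, so Hurwitz's theorem extends the result to hard cores. The coefficient estimates below pass to this limit in the same way. ∎

### Critical thermodynamics

*Short walks.* The increments outside a span are independent of its collision, so Eq. (14) implies

$$\mathbb P_0(M_{a,k},X_\ell=0)\le\frac{C\gamma}{Jk(\ell-k)}. \tag{24}$$

There are $(\ell-k)/\tau$ possible cells for lag $k$. Summing and using Eq. (6),

$$|c_\ell-p_\ell(0)|\le C\gamma\ln(\ell+1)/J. \tag{25}$$

*Long walks.* We next show that

$$4\pi J\ell\,c_\ell\to e^{-2s}\qquad\text{if }\kappa\ell\to s\in(0,\infty). \tag{26}$$

Divide $[0,\ell]$ into $b=\lfloor\ell/m\rfloor-1$ blocks of length $m$ and one final block. By Eq. (18), $b\to\infty$ and $b\alpha\to s$.

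At most $C\min(bk,\ell-k)$ spans of lag $k$ straddle a block boundary. By Eq. (24), their total contribution is $O(\gamma\ln b/J)=o(1/J\ell)$. Marks inside the final block contribute $O(A/J\ell)$. Once both kinds are discarded, the sign factorizes over independent blocks. Let $\pi_m$ be the law of $X_m$ conditioned on $n_m$ being odd. Each of the $b$ blocks has signed kernel $p_m-2\alpha\pi_m$, so

$$c_\ell=\sum_{j=0}^b\binom bj(-2\alpha)^j\,(\pi_m^{*j}*p_{\ell-jm})(0)+o(1/J\ell).$$

For fixed $\epsilon'>0$, a fourth-moment bound gives $\mathbb P(|X_m|>\epsilon'\sqrt{J\ell})=O(b^{-2})=o(\alpha)$. Thus $\pi_m$ concentrates on displacements $o(\sqrt{J\ell})$. After multiplication by $4\pi J\ell$, the $j$th term tends to $(-2s)^j/j!$ and is bounded by $C(j+2)(2b\alpha)^j/j!$. Dominated convergence proves Eq. (26).

*Proof of Theorem 3.* Consider

$$E(x)=4\pi JN(e^{\kappa x})+\ln\big(1-e^{(x-2)\kappa}\big).$$

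For $\operatorname{Re}x<0$ it has the expansion

$$E(x)=\sum_{\ell\ge1}\big(4\pi J\ell c_\ell-e^{-2\kappa\ell}\big)\frac{e^{\kappa x\ell}}\ell .$$

Any compact subset of $\operatorname{Re}x<2$ is mapped into $\Omega_\varepsilon$ for a suitable $\varepsilon$ and all large $J$. On such a set, Eq. (25) bounds the sum of the terms $\ell\le s_0/\kappa$ by a constant times $s_0+1/J$, for $0<s_0\le1$. Together with Eq. (23), this shows that $E$ is locally bounded on $\operatorname{Re}x<2$, uniformly in $J$ and $U$.

For real $x<0$, the terms $\ell>s_0/\kappa$ sum to $o(1)$, by Eq. (26) and $|c_\ell|\le p_\ell(0)$. Letting $s_0\to0$ gives $E(x)\to0$ there. Apply Vitali's theorem along any sequence with $J\to\infty$ and arbitrary $U$. It shows that $E$ and all its derivatives tend to zero locally uniformly on $\operatorname{Re}x<2$. This proves Eq. (4).

At $\mu=\mu_0$ the pressure per site is $P=T\sum_\ell c_\ell/\ell$. Equation (25) and dominated convergence give $4\pi tP/T^2\to\pi^2/6$. Since $P$ is convex in $T$, difference quotients between $T$ and $(1\pm\epsilon')T$ show that both one-sided derivatives satisfy

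$$S=\partial_TP=\Big[\frac{\pi^2}3+o(1)\Big]\frac T{4\pi t}.$$

At fixed $U/t$ we have $\ln(1/\kappa)=[1+o(1)]\ln\ln(t/T)$. Dividing $S$ by the occupation from Eq. (4) at $x=0$ gives Eq. (5). ∎
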